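\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\epsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bD}{\mathbf D}
\newcommand{\bL}{\mathbf L}
\newcommand{\bM}{\mathbf M}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\newcommand{\br}{\mathbf r}
\newcommand{\bx}{\mathbf x}
\newcommand{\bk}{\mathbf k}
\newcommand{\bPhi}{\boldsymbol\Phi}
\newcommand{\Id}{\mathrm{Id}}
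\newcommand{\tr}{\operatorname{tr}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}

\begin{document}
\title{Invariant tori for classical atoms, negative ions and molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the analogue of Arnold's planetary theorem for point charges in
space. For every atom, every atomic ion of charge at least $-1$ and every
neutral molecule, the classical Coulomb problem has a set of positive measure
of bounded, collisionless, quasi--periodic motions. The same holds for any
neutral system of charges whose masses avoid finitely many hyperplanes. No mass
or charge is assumed small. The proof develops Pinzari's analysis of the dipole
Hamiltonian. Its splitting into a radial and a tangential part shows how a
neutral pair binds a third particle, as in ${\rm H}^-$. Its comparison with a
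translation gives a secular normal form which allows an induction on the number
of particles.
\end{abstract}

{\footnotesize\noindent{\bf Keywords:} Coulomb many--body problem, negative
hydrogen ion, averaging, properly--degenerate {\sc kam} theory.

\noindent{\bf MSC numbers:} 70F10, 70H08, 37J40, 37J35, 70K65.}

\tableofcontents

\section{Introduction and results}

{\bf\large 1.1} Consider $1+n\ge3$ particles in $\R^3$, with masses $m_i>0$,
charges $q_i\ne0$ and Hamiltonian
\begin{equation}\label{H}
H=\sum_{i=0}^n\frac{|\bp_i|^2}{2m_i}+\sum_{i<j}\frac{q_iq_j}{|\bx_i-\bx_j|}\,.
\end{equation}
We always keep the centre of mass at rest. We call the system {\sl {\sc kam}
stable} if its collisionless quasi--periodic motions with $3n-1$ independent
frequencies fill a set of positive Lebesgue measure. Such motions are bounded
for all time. For gravitation, this property is the content of the following
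theorem, stated by Arnold and proved in increasing generality over forty years.

\begin{theorem}[\cite{Ar,Ro,Fe04,CP}]
The spatial Newtonian problem of one star and $n$ planets is {\sc kam} stable
if the masses of the planets are multiplied by a sufficiently small factor.
\end{theorem}

\noindent For three gravitating bodies, small masses may be replaced by a large
ratio of semi--axes \cite{Fe02,Zh}. An announcement by F\'ejoz concerning more
bodies is reported in \cite{Pi14}.

The corresponding question for \eqref{H} is older. The quantization rules of
Bohr and Sommerfeld presuppose invariant tori \cite{Ei}, and Born and
Heisenberg \cite{BH} looked for them in helium by formal secular theory; see
also \cite{Pe}. Energy gives no confinement, since one electron can fall
towards the nucleus and expel another. In numerical experiments most orbits of
helium do ionize, although islands of stability have been observed
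\cite{RW,TRR}. Rigorous work has produced special periodic orbits, for
instance the collinear ones of \cite{CFV,BCT}. We know of no proof of {\sc kam}
stability for a neutral atom with three or more electrons, for a negative ion,
or for a neutral molecule.

There are three obstacles to the planetary proofs. First, the electrons of a
neutral atom do not interact weakly. Secondly, a cluster of charges has a dipole
moment about its centre of mass, which a cluster of masses has not. Thirdly, a
cluster may be neutral, and then a distant particle has no Keplerian motion
from which to start.

\bigskip\noindent{\bf\large 1.2} We prove two theorems.

\smallskip{\bf a) Binding to a neutral pair.}

\begin{thmA}
Let $n=2$, $q_0+q_1=0$ and $q_1q_2(m_0-m_1)>0$. Then \eqref{H} is {\sc kam}
stable. In particular, so is the negative hydrogen ion.
\end{thmA}

\noindent In the motions we find for ${\rm H}^-$, one electron describes a
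slowly turning ellipse of eccentricity about $0.72$. The other stays very far
away, near the line of apsides, and turns with it.

\smallskip{\bf b) Any number of particles.} Put $Z_k=q_0+\dots+q_k$ and
$M_k=m_0+\dots+m_k$.

\begin{thmB}
Assume that the particles can be numbered so that $q_0q_1<0$ and, for each
$2\le k\le n$, one of the following holds:
\begin{itemize}
\item[\rm(a)] $Z_{k-1}q_k<0$ and, if $k<n$,
$Z_{k-1}m_k^2+q_kM_{k-1}^2\ne0$;
\item[\rm(b)] $Z_{k-1}=0$ and $q_{k-1}q_k(M_{k-2}-m_{k-1})>0$.
\end{itemize}
Then \eqref{H} is {\sc kam} stable.
\end{thmB}

Call {\sl electron} a particle of mass $1$ and charge $-1$, and {\sl nucleus}
a particle of integer charge $q\ge1$ and mass greater than $\sqrt q$. Physical
nuclei satisfy this inequality by a wide margin.

\begin{corC}
The following systems of at least three particles are {\sc kam} stable:
\begin{itemize}
\item[\rm(i)] a nucleus of charge $q$ with at most $q+1$ electrons;
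\item[\rm(ii)] every neutral system of nuclei and electrons;
\item[\rm(iii)] every neutral system of charges $\pm1$ whose masses are not
all equal;
\item[\rm(iv)] every neutral system whose masses lie outside a finite union of
hyperplanes, determined by the charges.
\end{itemize}
\end{corC}

\bigskip\noindent{\bf\large 1.3} Both proofs start from \cite[\S2]{Pi}. To
compute the mean quadrupolar interaction of two planets, Pinzari introduces
there an auxiliary problem, that of Kepler with an added fixed dipole, and
normalizes it in two ways. On the one hand, the dipole and the centrifugal
potential both decay as $r^{-2}$, so that a tangential problem splits off from
the radial one. On the other hand, a dipole is an infinitesimal translation of
the centre. Its mean therefore vanishes, and its second--order effect is
opposite to that of a quadrupole. For charges the dipole is really present, and
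each of these two observations removes one of our obstacles.

Theorem A comes from the splitting. Far from a neutral pair, the radial motion
has the potential $h/r^2+B/r^3$, where $h$ is the tangential Hamiltonian and
$B$ comes from the quadrupole. We show that $h$ has non--degenerate tori on its
{\sl zero} level, with $B>0$. When $h$ is slightly negative, the potential has
a well at a large distance.

Theorem B comes from the translation. We replace one particle of a
two--body system, or of a system as in Theorem A, by a small cluster which is
already known to be stable. Some comments are in order.

\begin{itemize}
\item[--] Inductions on clusters were used by Khanin \cite{Kh} for point
vortices. For $n=2$, case (a) is of the same kind as the lunar theorems
\cite{Fe02,Zh}. It serves here to start the induction.
\item[--] The quantum counterpart of $h$ is the dipole operator of Gailitis and
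Damburg \cite{GD}, and its additional integral is known in atomic physics
\cite{NO,He}. We compute its actions by writing it as a Gaudin system
\cite{Ga} and using the factorization method of \cite{RS}.
\item[--] The motions have widely separated scales and do not resemble chemical
bonds. We do not estimate their measure. Neutral systems of more than two
charges $\pm1$ with equal masses remain open.
\end{itemize}

\noindent{\bf\large 1.4} The technical tool for Theorem B is Proposition
\ref{formula}. It extends the identity of \cite{Pi} to a dipole which has its
own dynamics and lies in the field of several moving charges. The components of
such a dipole do not Poisson--commute. The translation then leaves a new term,
of order $r^{-5/2}$ and hence larger than the quadrupole. This term is linear
in the angular momentum of the cluster, and the secular system remains
integrable through the quadrupolar order.

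\section{An asymptotic formula for the interaction with a cluster}

\subsection{Kolmogorov tori}
Our convention is $\{x,p\}=1$, $\dot f=\{f,H\}$. Let $J$ be the length of the
total angular momentum, and $\Sigma$ the set where this vector is a positive
multiple of the vertical unit vector $\mathbf e_3$. The set $\Sigma$ is a
symplectic manifold of dimension $2(3n-1)$. It is invariant under the flows of
rotation--invariant functions, so their brackets may be computed before
restricting to it.

\begin{definition}
An {\sl adapted chart} is a system of real--analytic symplectic coordinates
$(I,\theta)\in\mathcal U\times\T^{3n-1}$ on a collisionless open subset of
$\Sigma$, such that $J$ is one of the actions. The set $\{I=I_*\}$ is a {\sl
Kolmogorov torus} if
$H={\rm const}+\omega\cdot(I-I_*)+O(|I-I_*|^2)$, the vector $\omega$ is
Diophantine, and the mean of $\partial_I^2H(I_*,\cdot)$ is invertible.
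\end{definition}

For every $K$, Birkhoff normalization gives an adapted chart around such a
torus in which
\begin{equation}\label{bnf}
H=N(I)+O(|I-I_*|^K),\qquad\det\partial^2N(I_*)\ne0 .
\end{equation}
One Kolmogorov torus implies {\sc kam} stability (Appendix \ref{appKAM}).

\subsection{Averaging}
Let $\xi$ be a list of small variables, one of which is a parameter $\e$. Each
has a positive weight, equal to $1$ unless otherwise stated. Let $\cR$ be the
ring of germs of real--analytic functions of $(\theta,z,\xi)$ along
$\T^s\times\mathcal Z\times\{0\}$, where $\mathcal Z$ is a compact subset of an
analytic manifold. The {\sl order} of $f\in\cR$ is the least weight in its
Taylor series in $\xi$. We write $O(\e^j)$ for an element of $\e^j\cR$. The
sign $\equiv$ means equality up to $O(|\xi|^K)$, where $K$ is arbitrarily large
and is fixed before $\e$ is taken small.

\begin{lemma}\label{aver}
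Let $\cR$ carry a Poisson bracket whose coefficients belong to $\cR$ and do not
depend on $\theta$, and for which $\e$ is a constant. Let $N\in\cR$ be
independent of $\theta$, with
$$\{f,N\}=\e^\nu\big(\varpi(z)\,\omega\cdot\partial_\theta f+\mathcal Vf\big),$$
where $\varpi$ has no zeros, $\omega$ is Diophantine and the vector field
$\mathcal V$ strictly raises the order. Let $P=O(\e^p)$, $p>\nu$, have
$\theta$--mean $\bar P$. Then a canonical map, $O(\e^{p-\nu})$--close to the
identity, takes $N+P$ to a function $\equiv N+\bar P+N'$, where
$N'=O(\e^{2p-\nu})$ does not depend on $\theta$.
\end{lemma}

\begin{proof}
The operator $\varpi\omega\cdot\partial_\theta$ is invertible on germs of zero
mean, and $\mathcal V$ preserves them. A finite Neumann series thus inverts
their sum up to any prescribed order. Suppose the Hamiltonian is
$\equiv N+\bar P+N'+\tilde P$, where $\tilde P=O(\e^j)$ has zero mean and
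$j\ge p$. Choose $\chi=O(\e^{j-\nu})$ with $\{\chi,N\}\equiv-\tilde P$ and
apply $\exp\{\chi,\cdot\}$. This replaces $\tilde P$ by a term
$O(\e^{j+p-\nu})$, whose mean we add to $N'$. Terms $O(|\xi|^K)$ remain such,
because $\xi$ moves by $O(\e)$. After finitely many steps, $j\ge K$.
\end{proof}

\begin{remark}\label{rep}
If $N$ and $P$ do not depend on some further angles, we apply the lemma to the
functions independent of them. The conjugate actions are then parameters, and
the map extends to those angles by quadrature. Terms depending only on these
actions may be left out of $N$. In this way $J$ is always preserved, and the
lemma can be used repeatedly.
\end{remark}

\subsection{The cluster and the outer system}\label{setting}
Single out a {\sl cluster} of particles, with total mass $M$, total charge
$Z\ne0$, and positions $\mathbf y_i$ relative to its centre of mass. Put
$$\bD=\sum q_i\mathbf y_i,\qquad\cQ=\sum q_i\mathbf y_i\mathbf y_i^T .$$
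The {\sl outer system} is obtained by replacing the cluster by one point of
mass $M$ and charge $Z$. Let $\bp$ be the momentum of this point and $\phi$ the
potential of the other particles. The derivatives of $\phi$ are evaluated at
the point. We allow two kinds of cluster and two kinds of outer system:
\begin{itemize}
\item[(C1)] an attracting pair, with Delaunay variables $(\Lambda,C,\ell,g)$,
$0<C<\Lambda$;
\item[(C2)] a cluster of at least three particles near a Kolmogorov torus, in
a chart \eqref{bnf};
\item[(O1)] an attracting pair near an ellipse of eccentricity in $(0,1)$, with
Delaunay variables $(\Lambda',\Phi,\ell',g')$;
\item[(O2)] an outer system of three particles near a Kolmogorov torus, in a
chart \eqref{bnf}.
\end{itemize}
The {\sl fast actions} of the cluster are denoted by $I$. In case (C1) there is
only $I=\Lambda$, near $I_*=1$. In case (C2) all actions are fast. The fast
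actions $I'$ of the outer system are defined likewise, and $N_\inn(I)$,
$N_\out(I')$ are the two integrable Hamiltonians. We multiply outer lengths by
$\e^{-2}$ and outer momenta by $\e$. Thus $\e I'$ is near a fixed $I'_*$, the
outer energy is $O(\e^2)$ and the outer frequencies are of order $\e^3$.

Let $\bC$, $\bPhi$ be the angular momenta of the two systems and $C$, $\Phi$
their lengths. We join the charts by Jacobi's elimination of the nodes. Apply
the rotations $R_3(\zeta)R_1(i_1)$ and $R_3(\zeta)R_1(-i_2)$ to the two states,
where
$$C\sin i_1=\Phi\sin i_2,\qquad C\cos i_1+\Phi\cos i_2=J .$$
This adds $C\cos i_1\,d\zeta+\Phi\cos i_2\,d\zeta=J\,d\zeta$ to the sum of the
Liouville forms, so it gives an adapted chart of the whole system. We put
$\Theta=J-\Phi$ and work where $|\Theta|<C$. With $\bk=\bPhi/\Phi$,
\begin{equation}\label{geom}
\bk=\mathbf e_3+O(\e),\qquad C_3=\Theta+O(\e),\qquad
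\bC\cdot\bk=\Theta+\frac{\Theta^2-C^2}{2\Phi}\,.
\end{equation}
As coordinates we use $\Theta$, the actions of the cluster, the outer actions
multiplied by $\e$, and the angles. The small variables are
$\xi=(\e,I-I_*,\e I'-I'_*)$. The brackets and the two rotations are analytic in
these coordinates, and Taylor's formula gives
\begin{equation}\label{multi}
H=H_\inn+H_\out+\bD\cdot\nabla\phi+\tfrac12\tr(\cQ\nabla^2\phi)+O(\e^8),
\end{equation}
with $\bp=O(\e)$, $\nabla\phi=O(\e^4)$ and $\nabla^2\phi=O(\e^6)$.

Let $\bar\bD$, $\bar\cQ$ be the means over the fast angles of the cluster. In
both cases
\begin{equation}\label{so4}
\bar\bD=\delta(I)\bA,\qquad\{A_i,A_j\}=\varepsilon_{ijk}C_k,\qquad
\{A_i,C_j\}=\varepsilon_{ijk}A_k,
\end{equation}
and $I$ commutes with $\bA$ and $\bC$. In case (C1), $\bA$ is $\Lambda$ times
the eccentricity vector and $\delta\ne0$; see Appendix \ref{appKep}. In case
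(C2) the rotation about $\bC$ is a fast angle, so that
\begin{equation}\label{dQ}
\bar\bD=d(I)\,\bC/C,\qquad\bar\cQ=Q(I)\,\bC\bC^T/C^2+\text{a multiple of }\Id .
\end{equation}
We then take $\bA=\bC$ and $\delta=d/C$.

Let $\av\cdot$ be the mean over all outer angles. Since $\phi$ is harmonic,
symmetry about $\bk$ allows us to define functions $\tau,\Gamma,\sigma$ of the
outer actions by
$$\av{\nabla^2\phi}=\frac\tau2(3\bk\bk^T-\Id),\quad
\av{\bp\times\nabla\phi}=-2Z\Gamma\,\bk,\quad
\av{\bp\times(\bp\times\nabla\phi)}=3Z^2\sigma\,\bk .$$
Here $\Gamma=O(\e^5)$ and $\tau,\sigma=O(\e^6)$. Finally put
$$X=\frac{\delta^2\tau}{4Z}\,,\qquad Y=\frac{\delta^2\Gamma}{2\Phi}\,.$$
In case (O1), let $q$ be the distant charge and $\br$ its position relative to
the point, with $r=|\br|$. Then $\nabla\phi=q\br/r^3$ and
$\bp\times\nabla\phi=q\bPhi/r^3$. Hence, by \eqref{outerav},
\begin{equation}\label{O1}
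\tau=-q\av{r^{-3}}=\frac{\rm const}{\Lambda'^3\Phi^3}\,,\quad\frac\tau Z>0,
\quad\Gamma=\frac{\Phi\tau}{2Z}\,,\quad X=Y,\quad\sigma=0 .
\end{equation}

\subsection{The formula}
We call {\sl exceptional} the case (C2), (O1) with $d(I_*)=0$.

\begin{proposition}\label{formula}
Outside the exceptional case, a canonical map which preserves $J$ and is
$O(\e)$--close to the identity gives
\begin{align}
H&\equiv N_\inn(I)+N_\out(I')-\delta^2\Gamma\,\Theta+F+O(\e^7),\label{nf}\\
F&=\frac\tau4(3\bar\cQ_{33}-\tr\bar\cQ)+X(|\bA|^2-3A_3^2)+Y(C^2-\Theta^2)
+\delta^3\sigma A_3 .\label{F}
\end{align}
The right side of \eqref{nf} depends on no angle, except $g$ in case {\rm(C1)}.
In the exceptional case the same normal form holds where $\Theta\ne0$, provided
that $Q(I_*)\ne0$ and that $(I-I_*)/\e$ is used as a coordinate in place of $I$.
\end{proposition}

\begin{proof}
Average \eqref{multi} over the fast angles of the cluster, by Lemma \ref{aver}
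with $N=N_\inn+H_\out$, $\nu=0$, $p=4$. We get
$$H\equiv N_\inn+H_\out+P+\tfrac12\tr(\bar\cQ\nabla^2\phi)+O(\e^8),\qquad
P=\delta\,\bA\cdot\nabla\phi .$$
Next, translate the point to the mean centre of charge. The generator is
$$\chi=\frac\delta Z\,\bA\cdot\bp=O(\e).$$
Newton's equation $\{\bp,H_\out\}=-Z\nabla\phi$ gives $\{\chi,H_\out\}=-P$. So
$\exp\{\chi,\cdot\}$ replaces $P$ by
$\frac12\{\chi,P\}+\frac13\{\chi,\{\chi,P\}\}+O(\e^7)$. By \eqref{so4} and
$\{p_i,\partial_j\phi\}=-\partial_i\partial_j\phi$, the perturbation of
$N_\inn+H_\out$ becomes
\begin{equation}\label{transl}
\begin{split}
&\frac{\delta^2}{2Z}\,\bC\cdot(\bp\times\nabla\phi)
+\frac12\tr\Big[\Big(\bar\cQ-\frac{\delta^2}Z\bA\bA^T\Big)\nabla^2\phi\Big]\\
&\qquad+\frac{\delta^3}{3Z^2}\,\bA\cdot\big(\bp\times(\bp\times\nabla\phi)\big)
+O(\e^7).
\end{split}
\end{equation}
Average this over the fast outer angles, with $\nu=3$, $p=5$. The error is
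$O(\e^7)$. By \eqref{geom}, the mean of \eqref{transl} over all outer angles is
$-\delta^2\Gamma\Theta+F+O(\e^7)$. This settles case (O2).

In case (O1) the angle $g'$ remains. By \eqref{outerav}, the $\ell'$--means of
the first two terms of \eqref{transl} do not depend on it. Note that
$\{g',\Theta\}=-1$. If $\delta(I_*)\ne0$, we average over $g'$ with
$N=-\delta^2\Gamma\Theta$, $\nu=5$, $p=6$, and the error is again $O(\e^7)$.

In the exceptional case, the new coordinate makes $\delta=O(\e)$. The
perturbation is then
\begin{equation}\label{exc}
\frac{\tau Q}4\Big(\frac{3\Theta^2}{C^2}-1\Big)+O(\e^7),
\end{equation}
with $Q$ and $C$ evaluated at $I_*$. Its leading term has non--zero
$\Theta$--derivative. We take it as $N$, with $\nu=6$, $p=7$.
\end{proof}

\section{Proof of Theorem A}

\subsection{Step 1: The radial and tangential parts}
Particles $0,1$ form a pair as in (C1), now with $Z=0$. Let $\br=r\bn$,
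$|\bn|=1$, be the position of particle $2$ relative to their centre of mass,
and $\bPhi$ the corresponding angular momentum. Choose the unit of mass so
that the corresponding reduced mass is $1$. Put $r=\e^{-2}\rho$ and $u=rp_r$,
so that $\{\rho,u\}=\rho$. In this section $u$ and $\bPhi$ stay {\sl bounded}
as $\e\to0$. Then $H=N_\inn(\Lambda)+O(\e^4)$. Averaging over $\ell$, with
$\nu=0$ and $p=4$, gives
\begin{equation}\label{split}
H\equiv N_\inn(\Lambda)+\frac{\e^4}{\rho^2}\Big(\frac{u^2}2+h\Big)
+\frac{\e^6}{\rho^3}B+O(\e^8),
\end{equation}
where, by Appendix \ref{appKep},
\begin{align*}
h&=\tfrac12|\bPhi|^2+b\,\bA\cdot\bn,\\
B&=\frac{q_2c_2a^2}{4\Lambda^2}
\big(\Lambda^2-6|\bA|^2+15(\bA\cdot\bn)^2-3(\bC\cdot\bn)^2\big).
\end{align*}
Here $b=q_2\delta$ is a non--zero multiple of $\Lambda$. Replacing $\bA$ by
$-\bA$ if necessary, we take $b>0$. The hypothesis of Theorem A says that
$q_2c_2=q_1q_2(m_0-m_1)/(m_0+m_1)>0$.

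The function $h$ lives on the eight--dimensional manifold obtained from
$\Sigma$ by omitting $(\rho,u)$. At $\Lambda=1$ define $\kappa,e,C_*>0$ by
$$\frac{\kappa^3}{\kappa+2}=b^2,\qquad e^2=\frac\kappa{\kappa+2}\,,\qquad
C_*^2=\frac2{\kappa+2}\,,$$
so that $b=\kappa e$. Consider the two--dimensional torus
$$\cT_*:\quad\Lambda=1,\quad\bn\perp\mathbf e_3,\quad\bA=-e\bn,\quad
\bC=C_*\mathbf e_3,\quad\bPhi=\kappa\bC .$$
On $\cT_*$ we have $h=0$, $J=J_*:=(1+\kappa)C_*$, and
$B=\frac14q_2c_2a^2(1+9e^2)>0$.

\subsection{Step 2: The tangential actions}
For complex $\lambda$ put
$$\bL(\lambda)=\frac{\lambda\bC+\bA}{\lambda^2-1}+\frac\bPhi\lambda
-\frac{b\,\bn}{\lambda^2}\,,\qquad T=\bPhi\cdot\bA-b\,\bC\cdot\bn .$$
We have $\bC\cdot\bA=\bPhi\cdot\bn=0$ and $C^2+|\bA|^2=\Lambda^2$. So the
bilinear square of $\bL$ is
\begin{equation}\label{L2}
\bL^2=\frac{b^2}{\lambda^4}+\frac{\Lambda^2}{(\lambda^2-1)^2}
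+\frac{J^2\lambda^2+2T\lambda-2h}{\lambda^2(\lambda^2-1)}\,.
\end{equation}
The vectors $(\bC\pm\bA)/2$ are commuting angular momenta, and $\bPhi$
generates the rotations of $\bn$. It follows that
$\{L_i(\lambda),L_j(\mu)\}=\varepsilon_{ijk}
(L_k(\lambda)-L_k(\mu))/(\mu-\lambda)$, whence
\begin{equation}\label{lax}
\{\bL(\mu),\tfrac12\bL(\lambda)^2\}
=\frac{\bL(\lambda)\times\bL(\mu)}{\lambda-\mu}\,.
\end{equation}
In particular $\Lambda,J,h,T$ commute.

Write $v=\lambda^2$ and $v_*=\kappa/(1+\kappa)$. On $\cT_*$,
\begin{equation}\label{Lstar}
\bL=\frac{(1+\kappa)(v-v_*)}{v(v-1)}\,(\lambda\bC-e\bn).
\end{equation}
The last factor has square $S^2$, where $S=(e^2+C_*^2v)^{1/2}$. Taking
$S(v_*)>0$ fixes a branch of $\sqrt{\bL^2}$ on small circles $\gamma_\pm$
around $\pm\sqrt{v_*}$. This branch persists near $\cT_*$, where we define the
real--analytic functions
$$I_\pm=\mp\frac1{2\pi i}\oint_{\gamma_\pm}\sqrt{\bL(\lambda)^2}\,d\lambda .$$

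\begin{lemma}\label{period}
Near $\cT_*$, the flows of $I_+$ and $I_-$ are $2\pi$--periodic.
\end{lemma}

\begin{proof}
Put $\hat\bL=\bL/\sqrt{\bL^2}$. On $\cT_*$ this vector is holomorphic inside
$\gamma_\pm$, so $dI_\pm=\mp\frac1{2\pi i}\oint\hat\bL\cdot d\bL\,d\lambda=0$
there. The flows are thus defined for time $2\pi$ near $\cT_*$.

Fix one circle $\gamma$. By \eqref{lax}, up to reversing time the flow is
$$\dot\bL(\mu)=\bM(\mu)\times\bL(\mu),\qquad
\bM(\mu)=\frac1{2\pi i}\oint_\gamma\frac{\hat\bL(\lambda)}{\lambda-\mu}
\,d\lambda .$$
The integral defines holomorphic functions $\bM_1$ inside and $\bM_2$ outside
$\gamma$. They satisfy $\bM_2(\infty)=0$, and $\bM_1-\bM_2=\hat\bL$ on
$\gamma$. Identify vectors with skew matrices and solve $\dot g_j=\bM_jg_j$,
$g_j|_{t=0}=\Id$, in ${\rm SO}(3,\mathbb C)$. Then $\bL_t=g_2\bL_0$, and on
$\gamma$
$$\frac d{dt}(g_2^{-1}g_1)=g_2^{-1}\hat\bL_t\,g_1=\hat\bL_0\,g_2^{-1}g_1 .$$
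Since $\hat\bL_0$ has square $1$ as a vector, $\exp(2\pi\hat\bL_0)=\Id$. At
$t=2\pi$ the functions $g_1,g_2$ therefore agree on $\gamma$, and by
Liouville's theorem both equal $\Id$. So $\bL$ returns to its initial value,
and with it $\bC,\bA,\bPhi,\bn$.

The time--$2\pi$ map can thus only shift $\ell$. As the map is canonical, the
shift depends on $\Lambda$ alone. It vanishes because, by homogeneity, a
dilate of $\cT_*$ consists of fixed points for each $\Lambda$ near $1$.
\end{proof}

\subsection{Step 3: The curvature of the zero level}

\begin{lemma}\label{curv}
Every neighbourhood of $\cT_*$ contains an action--angle chart with actions
$I=(\Lambda,J,I_1,I_2)$ and $h=h(I)$, and a value $I_*$ at which
\begin{itemize}
\item[\rm(i)] $\Lambda=1$, $h=0$, and $(\partial_{I_1}h,\partial_{I_2}h)$ is
Diophantine;
\item[\rm(ii)] $\partial^2h$ is non--degenerate on the plane $d\Lambda=dh=0$.
\end{itemize}
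\end{lemma}

\begin{proof}
Fix $\Lambda=1$ and put $j=J^2-J_*^2$, $W=j\lambda^2+2T\lambda-2h$. Write $O_k$
for terms of degree at least $k$ in $(j,h,T)$. By \eqref{L2} and
\eqref{Lstar}, $\sqrt{\bL^2}$ differs from its value on $\cT_*$ by
$$\frac W{2(1+\kappa)(v-v_*)S}
-\frac{W^2v(v-1)}{8(1+\kappa)^3(v-v_*)^3S^3}+O_3 .$$
Taking residues, we find
$$I_\pm=\frac{2h-v_*j\mp2\sqrt{v_*}\,T}{4\Omega}+O_2,\qquad
\Omega=\kappa\sqrt{\frac{\kappa+3}{\kappa+2}}\,.$$
So $(J,h,T)\mapsto(J,I_+,I_-)$ is a local diffeomorphism. The change
$T\to-T$ exchanges $I_+$ and $I_-$. On $h=0$, the same expansion gives for
$\Psi=I_++I_-$
$$\Psi=-\frac{v_*j}{2\Omega}
+\frac{j^2\,[v(v-1)R]''+4T^2\,[(v-1)R]''}{16(1+\kappa)^3}+O_3,
\qquad R=\frac{v^{3/2}}{S^3}\,,$$
where primes are $v$--derivatives at $v_*$. At that point
$$R=\Big(\frac{\kappa+2}{\kappa+3}\Big)^{3/2},\qquad
\frac{R'}R=\frac{3(\kappa+1)^2}{2\kappa(\kappa+3)}\,,\qquad
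\frac{R''}{R'}=\frac{(\kappa+1)(\kappa-7)}{2\kappa(\kappa+3)}\,.$$
Therefore
\begin{align*}
[(v-1)R]''&=\frac{(\kappa+1)(4\kappa+7)}{2\kappa(\kappa+3)}\,R'>0,\\
[v(v-1)R]''&=\Big(2+\frac{3(\kappa+1)(4\kappa^2+7\kappa-5)}
{4\kappa(\kappa+3)^2}\Big)R .
\end{align*}
At $(J,T)=(J_*,0)$ we obtain $\Psi_T=\Psi_{JT}=0$, $\Psi_{TT}>0$ and
\begin{align*}
\Psi_{JJ}&=-\frac{v_*}\Omega+\frac{J_*^2\,[v(v-1)R]''}{2(1+\kappa)^3}\\
&=-\sqrt{\frac{\kappa+2}{\kappa+3}}\;
\frac{4\kappa^3+12\kappa^2+15\kappa+15}{4\kappa(\kappa+3)^3}<0 .
\end{align*}
The surface $h=0$ in the space of $(J,I_+,I_-)$ is the graph of $\Psi$ over
$(J,I_--I_+)$, and $I_--I_+$ is odd in $T$ with non--zero derivative. So this
surface has non--zero Gaussian curvature near $(J_*,0,0)$.

It remains to find regular tori. Arbitrarily near $\cT_*$ there are planar
states with $\Lambda=1$, $h=0$ and $\bA$ not parallel to $\bn$. At such a
state $d\Lambda,dJ,dh$ are independent on planar variations. By reflection
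symmetry they vanish on the variation which tilts the two planes so that
$\bC$ changes by a horizontal vector $\mathbf w$ and $\bPhi$ by $-\mathbf w$.
On $\Sigma$ we have $T=J(A_3-bn_3)$. Using $\bC\cdot\bA=\bPhi\cdot\bn=0$, we
see that this variation changes $T$ by
$-J(\bA/C+b\bn/\Phi)\cdot\mathbf w$, which is non--zero for some $\mathbf w$.

Hence $\Lambda,J,I_+,I_-$ are independent at this state. By Lemma \ref{period}
they generate an action of $\T^4$, whose orbit stays near $\cT_*$. The
Arnold--Liouville theorem gives a chart whose actions are linear combinations
of them. The two--torus generated by $\Lambda$ and $J$ acts freely, so these
two functions can be taken among the actions. Property (ii) expresses the
non--vanishing of the curvature. For the same reason the Gauss map of the
surface is open, so a small displacement along it gives (i).
\end{proof}

\subsection{Step 4: The radial well and {\sc kam} Theory}
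Use the chart of Lemma \ref{curv} in \eqref{split}. Take $\xi=(\e,u,I-I_*)$,
with weight $2$ for $I-I_*$. The function $N=\e^4\rho^{-2}(u^2/2+h)$ has the
vector field
$$\e^4\rho^{-2}\big(\partial_Ih\cdot\partial_\theta+u\rho\,\partial_\rho
+(u^2+2h)\,\partial_u\big).$$
The last two terms raise the order, because $h(I_*)=0$. Lemma \ref{aver}
therefore applies to the angles conjugate to $I_1,I_2$, with $\nu=4$, $p=6$.
It replaces $B$ by its mean $\bar B(I)>0$ and makes the term $O(\e^8)$
independent of all four angles. Putting $u=\e\rho y$ and $h=-\e^2s$, we get
$$H\equiv N_\inn(\Lambda)+\e^6\Big(\frac{y^2}2-\frac s{\rho^2}
+\frac{\bar B(I)}{\rho^3}+O(\e^2)\Big),\qquad p_r\,dr=\e\,y\,d\rho .$$
This system has one degree of freedom. For $s$ near $1$ its potential $V$ has a
minimum at $\rho_0=3\bar B/(2s)$, where
$$V=-\frac s{3\rho_0^2}\,,\quad V''=\frac{2s}{\rho_0^4}\,,\quad
V'''=-\frac{16s}{\rho_0^5}\,,\quad V''''=\frac{120s}{\rho_0^6}\,.$$
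Let $\e\iota$ be the radial action. The integrable part of $H$ becomes
$$N=N_\inn(\Lambda)+\e^6E\big(\iota,-h(I)/\e^2,I,\e\big),$$
with $E$ analytic. The standard expansion for an anharmonic oscillator is
$V+\sqrt{V''}\,\iota+\big(\frac{V''''}{16V''}-\frac{5V'''^2}{48V''^2}\big)
\iota^2+\cdots$. For $E_0=E(\iota,s,I_*,0)$ it gives
$$E_0=\frac4{9\bar B^2}\Big(-\frac{s^3}3+\sqrt2\,s^{5/2}\iota
-\frac{35}{12}s^2\iota^2+O(\iota^3)\Big).$$
At $\iota=0$ the expression in parentheses has Hessian determinant
$(\frac{35}3-\frac{25}2)s^3\ne0$. Fix $s=1$ and a small $\iota>0$, so that
$\det\partial^2E_0\ne0$ and $\partial_sE_0\ne0$. Choose $I_\e=I_*+O(\e^2)$ with
$h(I_\e)=-\e^2$.

Take a basis $t_0,\dots,t_3$ of $I$--space, continuous in $\e$, on which
$(d\Lambda,dh)$ has at $I_\e$ the values $(0,-1)$, $(0,0)$, $(0,0)$, $(1,0)$.
In the basis $\partial_\iota,\ \e^2t_0,\ \e t_1,\ \e t_2,\ \e^3t_3$, the matrix
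$\e^{-6}\partial^2N$ tends to the block--diagonal matrix with blocks
$$\partial^2E_0,\qquad
-\partial_sE_0\,\big(\partial^2h(t_i,t_j)\big)_{i,j=1,2},\qquad N_\inn''(1).$$
All three are invertible. Lemma \ref{kam} yields a Kolmogorov torus for every
small $\e$, and Theorem A follows. \qed

\begin{remark}\label{seq}
We have found a sequence of Kolmogorov tori on which the tangential state tends
to $\cT_*$, while $r\to\infty$ and $p_r\to0$. Regard them as outer systems
(O2), with particle $0$ as the point, so that $Z=q_0=-q_1$. Put
$\bx=\bx_1-\bx_0$. Uniformly on these tori,
$$\partial_3^2\phi=Z|\bx|^{-3}+o(1),\qquad
\bp\times\nabla\phi=-ZC_*|\bx|^{-3}\mathbf e_3+o(1).$$
Their total angular momentum tends to $(1+\kappa)C_*$. Along a subsequence,
before the dilation of \S\ref{setting}, $\tau/Z$ thus has a positive limit,
$\sigma\to0$, and $2Z\Gamma/(\Phi\tau)\to1/(1+\kappa)$. The last quotient is
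$Y/X$.
\end{remark}

\section{Proof of Theorem B}

\subsection{Step 1: The secular motion of a pair}
In case (C1), one degree of freedom $(C,g)$ is left in \eqref{nf}. Put
$\Lambda=1$ and $U=\tau c_2a^2/8$. By Appendix \ref{appKep}, up to a term
independent of $(\Theta,C,g)$, the leading part of \eqref{F} is
$F_0+\delta^3\sigma A_3$, where
\begin{gather*}
F_0=\alpha(1-C^2)+\beta A_3^2+\gamma\Theta^2,\qquad
A_3^2=(1-C^2)\Big(1-\frac{\Theta^2}{C^2}\Big)\sin^2g,\\
\alpha=-6U+X-Y,\qquad\beta=15U-3X,\qquad\gamma=-3U-Y .
\end{gather*}

\begin{lemma}\label{LK}
Let $X,Y>0$ and $U\in\R$. For some $\Theta$, the function $F_0$ has a regular
closed orbit in $|\Theta|<C<1$ at which $\partial_G^2F_0\ne0$, where $G$ is the
action. If $X\ne Y$, there is also one at which
$\det\partial^2_{(\Theta,G)}F_0\ne0$.
\end{lemma}

\begin{proof}
If $\alpha=0$, then $\beta=-(X+5Y)/2$ and $\gamma=-(X+Y)/2$ are non--zero. The
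functions $A_3$ and $C_3=\Theta$ have commuting $2\pi$--periodic flows, so
$(\Theta,G)$ are affine functions of them. Any regular orbit with
$\Theta A_3\ne0$ will do.

Let $\alpha\ne0$. Take $\Theta<1$ so close to $1$ that
$\alpha_1=\alpha+\beta(1-\Theta^2)$ has the sign of $\alpha$. With $y=1-C$ and
$w=\alpha\cos^2g+\alpha_1\sin^2g$,
$$F_0=\gamma\Theta^2+2wy-(w+4\beta\Theta^2\sin^2g)y^2+O(y^3).$$
The orbits near $y=0$ are graphs over $g$, and we take for $G$ the mean of $y$.
Let $w_0=\pm\sqrt{\alpha\alpha_1}$ have the sign of $\alpha$. The means of
$w^{-1}$, $w^{-2}$ and $w^{-3}\sin^2g$ are $1/w_0$,
$(\alpha+\alpha_1)/(2w_0^3)$ and $(3\alpha+\alpha_1)/(8\alpha_1w_0^3)$. Solving
for $y$, averaging and inverting, we get
$$F_0=\gamma\Theta^2+2w_0G-\tfrac12(2\alpha+\beta+3\beta t)G^2+O(G^3),\qquad
t=\alpha\Theta^2/\alpha_1 .$$
So, at $G=0$,
$$\partial_G^2F_0=-(2\alpha+\beta+3\beta t),\qquad
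\det\partial^2F_0=-2\gamma(2\alpha+\beta)-2\beta(3\gamma+2\beta)t .$$
It suffices to show that these do not vanish identically in $\Theta$.

If $\alpha+\beta\ne0$, then $t$ is not constant. The first expression is not
identically zero, as $\alpha\ne0$. The second could be so only if
$\beta=\gamma=0$ or $2\alpha+\beta=3\gamma+2\beta=0$. These are excluded by
$$\beta+5\gamma=-3X-5Y,\qquad(3\gamma+2\beta)-7(2\alpha+\beta)=X+11Y .$$
If $\alpha+\beta=0$, then $t=1$, and the two expressions are $2\alpha$ and
$4\alpha(\gamma-\alpha)$. Since $(\alpha+\beta)+3(\alpha-\gamma)=X-Y$, the
second is non--zero when $X\ne Y$.
\end{proof}

\subsection{Step 2: The torsion}
In case (C1), pass to action--angle variables for \eqref{nf} near a regular
closed orbit. They depend analytically on $\e$ and on the other coordinates. In
all cases we now have an adapted chart in which $H\equiv N$, where $N$ has the
form \eqref{nf} and depends on the actions only. We evaluate $\partial^2N$ at
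$I=I_*$, $\e I'=I'_*$.

Besides $I$ and $I'$, use as linear coordinates the {\sl slow actions}:
$\Theta$, together with $\Phi$ in case (O1) and $G$ in case (C1). Each
derivative with respect to an outer action, at fixed $\Theta$, gains a factor
$\e$. Multiply the rows and the columns of $\partial^2N$ by $1$ for $I$, by
$\e^{-2}$ for $I'$, and by $\e^{-3}$ for the slow actions. Since
$N-N_\inn-N_\out=O(\e^5)$, the limit as $\e\to0$ is block--diagonal. The first
two blocks are the Hessians of the two undilated systems, which are invertible.
By Lemma \ref{kam}, we obtain a Kolmogorov torus as soon as the slow block is
invertible.

\smallskip{\sl Case {\rm(O1)}, not exceptional.} By \eqref{O1}, $X=Y>0$ and
$-\delta^2\partial_\Phi\Gamma=4Y$. In the order $(\Phi,\Theta,G)$, the slow
block is the limit of
$$\e^{-6}\begin{pmatrix}0&4Y&0\\4Y&F_{\Theta\Theta}&F_{\Theta G}\\
0&F_{\Theta G}&F_{GG}\end{pmatrix}.$$
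In case (C2) the last row and column are absent, and the block is invertible.
In case (C1) it is invertible at the first orbit of Lemma \ref{LK}.

\smallskip{\sl The exceptional case, with $Q(I_*)\ne0$.} Use the factor
$\e^{-4}$ for $\Phi$. In \eqref{exc}, each $I$--derivative of the remainder
costs a factor $\e^{-1}$. This gives $N_{I\Theta}=O(\e^6)$,
$N_{I\Phi},N_{I\Lambda'}=O(\e^7)$ and $N_{II}=\partial^2N_\inn+O(\e^5)$, so the
limit is still block--diagonal. The slow block is a non--zero multiple of the
Hessian of $\Phi^{-3}(C^2-3\Theta^2)$ with respect to $(\Phi,\Theta)$, at the
undilated value of $\Phi$. Its determinant is
$-\Phi^{-8}(72C^2+108\Theta^2)\ne0$.

\smallskip{\sl Case {\rm(O2)}.} The slow block is the limit of
$\e^{-6}\partial^2F$, taken with respect to the slow actions. In case (C2),
\eqref{dQ} and \eqref{F} give
$$\frac{C^2}2F_{\Theta\Theta}=\frac{3\tau}4Q
-d^2\Big(\frac{3\tau}{4Z}+\frac\Gamma{2\Phi}\Big)+O(\e^7).$$
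So the block is invertible if $\tau Q\ne0$ and $d^2/|Q|$ is below a threshold
that depends only on the outer torus. In case (C1), take the outer torus in the
sequence of Remark \ref{seq}. The limiting coefficients satisfy $X>Y>0$ and
$\sigma=0$, so the second part of Lemma \ref{LK} applies to them. Its
conclusion persists under small changes of $U,X,Y,\sigma$. Hence the block is
invertible for all tori far enough in the sequence.

\subsection{Step 3: The induction}
Let $\mathcal S_k$ be the system of particles $0,\dots,k$. Let $\br$ be the
position of particle $k$ relative to the centre of mass of $\mathcal S_{k-1}$.
Call a torus of $\mathcal S_k$ {\sl $\eta$--flat} if, at all its points, both
$|r_3|$ and the diameter of $\mathcal S_{k-1}$ are at most $\eta|\br|$. On such
a torus the moments of $\mathcal S_k$ satisfy
$$D_3=O(\eta|\br|),\qquad\cQ=c\,\br\br^T+O(\eta|\br|^2),\qquad
c=\frac{Z_{k-1}m_k^2+q_kM_{k-1}^2}{M_k^2}\,.$$
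For $2\le k<n$, either of (a), (b) gives $c\ne0$. Now $d$ and $Q$ are the means
of $D_3$ and of $\cQ_{33}-\frac12(\cQ_{11}+\cQ_{22})$. For small $\eta$ it
follows that
\begin{equation}\label{flat}
Q\ne0,\qquad d^2/|Q|=O(\eta^2).
\end{equation}

We prove by induction on $k\ge2$ that {\sl $\mathcal S_k$ has $\eta$--flat
Kolmogorov tori for every $\eta>0$.}

Suppose that (a) holds at $k$. Take $\mathcal S_{k-1}$ as the cluster. The
outer system is of type (O1). The cluster is of type (C1) if $k=2$. Otherwise,
by induction and \eqref{flat}, it is of type (C2) with $Q\ne0$. Step 2 gives a
Kolmogorov torus. On it the cluster is bounded and $|\br|$ is of order
$\e^{-2}$, so by \eqref{geom} it is $O(\e)$--flat.

Suppose that (b) holds at $k$. If $k=2$, use the tori of Remark \ref{seq}. If
$k\ge3$, take $\mathcal S_{k-2}$ as the cluster. Its charge is $-q_{k-1}\ne0$,
and (b) is exactly the hypothesis of Theorem A for the outer system. Choose an
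$\eta/2$--flat outer torus, far enough in the sequence of Remark \ref{seq}. If
$k=3$, the cluster is of type (C1). If $k\ge4$, use the induction and
\eqref{flat} to choose a torus of the cluster with $d^2/|Q|$ below the
threshold of this outer torus. In both cases Step 2 gives a Kolmogorov torus,
which is $\eta$--flat for small $\e$.

The case $k=n$ proves Theorem B. \qed

\begin{proof}[Proof of Corollary C]
In case (i), put the nucleus first. As long as $Z_{k-1}>0$ we have
$Z_{k-1}\le q_0<M_{k-1}^2$, so (a) holds. An electron added at $Z_{k-1}=0$
satisfies (b), because $M_{k-2}>1$.

For a neutral system, start with a particle of maximal mass. If $Z_{k-1}\ne0$,
choose $q_k$ of the opposite sign. If $Z_{k-1}=0$, choose $q_k$ of the sign of
$q_{k-1}$. Both choices are possible, since the remaining charges add up to
$-Z_{k-1}$. We have $M_{k-1}>m_k$ for $k\ge2$. So the hypotheses of Theorem B
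can fail only if $m_0=m_1$, or if
\begin{equation}\label{bad}
|Z_{k-1}|^{1/2}m_k=|q_k|^{1/2}M_{k-1}
\end{equation}
for some $k\ge2$. There are finitely many numberings, and (iv) follows.

In case (iii), $|Z_{k-1}|\le1$ excludes \eqref{bad}. Moreover, some particle of
maximal mass has a lighter particle of the opposite sign, so we can arrange
$m_0>m_1$.

In case (ii), $m_0>1=m_1$. A nucleus is added only when $|Z_{k-1}|\le1$, which
excludes \eqref{bad}. When an electron is added, $Z_{k-1}$ is at most the
charge of the last nucleus, hence less than $M_{k-1}^2$.
\end{proof}

\appendix
\section{Kolmogorov's Theorem}\label{appKAM}
We use the theorem in the following form. The smallness condition in its proof
\cite{BGGS} depends polynomially on all the constants.

\begin{theorem}\label{kolm}
For each $s\ge2$ there is $\nu_s>0$ with the following property. Let $L\ge2$,
and let $N(I)+P(I,\theta)$ be real--analytic on the complex
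$1/L$--neighbourhood of $\{I_0\}\times\T^s$. Assume that $|N|\le L$ and
$|P|\le L^{-\nu_s}$ there, that $\|\partial^2N(I_0)^{-1}\|\le L$, and that
$|k\cdot\partial N(I_0)|\ge L^{-1}|k|^{-s}$ for all non--zero
$k\in\mathbb Z^s$. Then there are real--analytic symplectic coordinates, on a
smaller domain, in which the Hamiltonian is
${\rm const}+\partial N(I_0)\cdot I+O(|I|^2)$, with invertible mean Hessian.
\end{theorem}

If $P$ does not depend on one angle, each step of Kolmogorov's iteration
preserves the conjugate action up to a constant. So adapted charts remain
adapted.

It is also classical that a Kolmogorov torus is accumulated by Diophantine
Lagrangian tori which fill a set of positive measure; see, e.g., \cite{EFK}.
Rotating such a subset of $\Sigma$ gives a set of positive measure in the whole
phase space.

\begin{lemma}\label{kam}
Fix $c>0$. Suppose that, for each $K$ and all sufficiently small $\e$, there is
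an adapted chart in which $H=N(I)+P$ on the complex $\e^c$--neighbourhood of a
real torus $\{I=I_\e\}$, with
$$|N|\le\e^{-c},\qquad\|\partial^2N(I_\e)^{-1}\|\le\e^{-c},\qquad|P|\le\e^K .$$
Then, for large $K$ and small $\e$, this neighbourhood contains a Kolmogorov
torus.
\end{lemma}

\begin{proof}
By Cauchy's estimates and the inverse function theorem, $\partial N$ maps a
small ball around $I_\e$, on which $\|(\partial^2N)^{-1}\|\le2\e^{-c}$, over a
ball of radius $\e^{c'}$. By the usual measure estimate, the latter contains a
Diophantine vector with exponent $3n-1$ and constant $\e^{c'+1}$. So Theorem
\ref{kolm} applies with $L=\e^{-c''}$. The exponents $c',c''$ do not depend on
$K$.
\end{proof}

In our applications $|\xi|=O(\e)$, so the terms neglected in $\equiv$ are
smaller than any prescribed power of $\e$. The charts are compositions of real
maps which are analytic in variables rescaled by fixed powers of $\e$. The
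shifts of the cyclic angles are analytic in the same variables, up to a fixed
power of $\e^{-1}$. Hence the requirement on the complex domain holds with $c$
independent of $K$. The bound on the inverse Hessian holds whenever the Hessian
has an invertible limit after a rescaling by fixed powers of $\e$.

\section{Keplerian averages}\label{appKep}
For a pair with $q_0q_1<0$ and $\bx=\bx_1-\bx_0$, we have $\bD=c_1\bx$ and
$\cQ=c_2\bx\bx^T$, where
$$c_1=\frac{q_1m_0-q_0m_1}{m_0+m_1}\ne0,\qquad
c_2=\frac{q_1m_0^2+q_0m_1^2}{(m_0+m_1)^2}\,.$$
The semi--major axis $a$ is proportional to $\Lambda^2$. With the eccentric
anomaly $E$ one has $\bx=a(\cos E-e,\sqrt{1-e^2}\sin E,0)$ and
$d\ell=(1-e\cos E)\,dE$. So the $\ell$--means are
$$\bar\bx=-\frac{3a}{2\Lambda}\bA,\qquad
\overline{\bx\bx^T}=\frac{a^2}{2\Lambda^2}
\big(C^2\,\Id+5\bA\bA^T-\bC\bC^T\big).$$
Thus $\delta=-3c_1a/(2\Lambda)$ and, for any unit vector $\bn$,
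$$3\,\bn\cdot\bar\cQ\bn-\tr\bar\cQ=\frac{c_2a^2}{2\Lambda^2}
\big(\Lambda^2-6|\bA|^2+15(\bA\cdot\bn)^2-3(\bC\cdot\bn)^2\big).$$

For the outer pair, with $\br=r\bn$ and true anomaly $f$, the measure
$r^{-3}d\ell'$ is a constant multiple of
$\Lambda'^{-3}\Phi^{-3}(1+e'\cos f)\,df$. Since $\bn\bn^T$ contains only even
harmonics of $f$,
\begin{equation}\label{outerav}
\frac1{2\pi}\int_\T\frac{3\bn\bn^T-\Id}{r^3}\,d\ell'
=\frac{\av{r^{-3}}}2(\Id-3\bk\bk^T),\qquad
\av{r^{-3}}=\frac{\rm const}{\Lambda'^3\Phi^3}\,.
\end{equation}
This is \cite[Proposition 2.1]{Pi}. The independence of the outer perihelion is
already in \cite{LZ}.

\end{document}
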